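\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{assumption}[proposition]{Assumption}
\numberwithin{equation}{section}

\newcommand\e{{\rm e}}
\newcommand\dd{\,{\rm d}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\title[Parallel flows sheared in two directions]{Rayleigh's criterion and enhanced dissipation\\ for parallel flows sheared in two directions}
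\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 35Q31, 76E05}
\keywords{Shear flows, streaks, Rayleigh criterion, enhanced dissipation, inviscid damping.}

\begin{document}

\begin{abstract}
We study the stability of a three-dimensional parallel flow whose velocity $v$ depends on both transverse variables and has no critical point. The flow need not be close to a planar or axisymmetric one. We first extend the criteria of Rayleigh and Fj{\o}rtoft: there is no inviscid instability if the second derivative of $v$ across its level curves has a fixed sign and dominates the second derivative along them. In particular, the Couette flow between two arbitrary convex cylinders has no growing mode for the Euler equations. We then prove that, in the absence of walls, solutions of the linearized Navier-Stokes equations decay at the optimal rate $\nu^{1/3}|k|^{2/3}$ of a passive scalar, provided the Euler equations have no unstable or neutral mode. The constants do not depend on the viscosity $\nu$. Nonlinear stability follows, with a threshold that is algebraic in $\nu$.
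\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Parallel shear flows are the basic steady states of hydrodynamic stability theory. When the velocity profile depends on a single transverse variable, the mechanisms at work at high Reynolds number are well identified. An inviscid instability requires an inflection point (Rayleigh) of a suitable type (Fj{\o}rtoft), see \cite{DR}. In stable situations, the shear carries perturbations to small scales. This damps the velocity across the shear ({\em inviscid damping}) and lets viscosity act long before the diffusive time ({\em enhanced dissipation}). Many parallel flows, however, vary in both transverse directions. This is so in a duct of general shape, and for the {\em streaks} that appear in a planar flow before it becomes turbulent. Neither Squire's transformation nor separation of variables is then available.

For a passive scalar, the higher-dimensional case was treated by Coti Zelati and Gallay \cite{CZG}. If the profile has no critical point and $\nu \le |k|$, they show that the Fourier mode with streamwise wave number $k$ decays at the rate $\nu^{1/3}|k|^{2/3}$. The scalar problem has since been studied for non-parallel flows too \cite{BCM,DJS}. Much less is known about the question that motivates it, namely the stability of the flow itself. In two dimensions, there is a rather complete linear theory for monotone profiles \cite{WZZ,AH,Jia,CWZ2}. In three dimensions, the available results concern special one-variable profiles, such as the Couette flow \cite{BGM,WZ,CWZ3}, the Kolmogorov flow \cite{LWZ}, and the pipe Poiseuille flow \cite{CWZ1}. Profiles depending on two variables appear in \cite{BGM,WZ,CWZ3}, but only as small perturbations of the Couette flow. Even the inviscid problem is poorly understood. The eigenvalue equation goes back to Hocking \cite{Ho}, and Deguchi \cite{De} derived by asymptotic methods a necessary condition for the existence of a {\em neutral} mode. We are not aware of a rigorous counterpart of Rayleigh's theorem.

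The purpose of this paper is to provide such a counterpart, and to carry the decay estimate of \cite{CZG} over to the Navier-Stokes equations, for profiles of arbitrary amplitude without critical points. Let $\Omega$ be a two-dimensional cross section, with variable $y=(y_1,y_2)$, and let $v:\overline\Omega\to\RR$ be smooth. The parallel flow $v(y)e_x$ is a steady solution of the Euler equations. It solves the Navier-Stokes equations with viscosity $\nu$ and body force $-\nu(\Delta v)e_x$. A perturbation of the form $\e^{ikx}U(y,t)$, where $U=(u_0,u)$ has streamwise component $u_0$ and transverse component $u$, obeys the linearized system
\begin{equation}\label{LNS}
\begin{aligned}
 \partial_t u_0+ikv\,u_0+u\cdot\nabla v+ikp &= \nu\Delta_k u_0\,,\\
 \partial_t u+ikv\,u+\nabla p &= \nu\Delta_k u\,,\qquad iku_0+\dv u=0\,.
\end{aligned}
\end{equation}
Here $\Delta_k=\Delta-k^2$, and derivatives act on $y$. By complex conjugation we can suppose that $k>0$. We denote $\TT=\RR/2\pi\ZZ$ and consider two geometries.

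\begin{assumption}\label{Hyp}
One of the following holds.

(B) $\Omega$ is a smooth bounded domain of $\RR^2$ or $\RR\times\TT$ whose boundary consists of two closed curves. The function $v$ is constant on each of them and has no critical point in $\overline\Omega$.

(U) $\Omega=\RR\times\TT$, the gradient of $v$ is bounded, $\inf\partial_1v>0$, and $|\partial^\alpha v|\le C_\alpha(1+|y_1|)^{-2}$ for $|\alpha|\ge2$.
\end{assumption}

Case (B) is used only for $\nu=0$, with $u$ tangent to the boundary. Case (U) is the usual setting for the three-dimensional Couette flow \cite{BGM,WZ}. If $\nu=0$ and $U$ is proportional to $\e^{-ikct}$, eliminating the velocity from \eqref{LNS} gives Hocking's equation
\begin{equation}\label{Hock}
 (v-c)\Delta_kp\,=\,2\nabla v\cdot\nabla p\quad\hbox{in }\Omega\,,\qquad \partial_np=0\quad\hbox{on }\partial\Omega\,.
\end{equation}

\begin{definition}\label{def:mode}
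A nonzero solution $p\in H^3(\Omega)$ of \eqref{Hock} is an {\em unstable mode} if $\Im c>0$. In case (U), it is a {\em neutral mode} if $c\in\RR$ and $\Delta_k^2p=(v-c-i0)^{-1}f$ for some $f\in H^1(\Omega)$.
\end{definition}

By elliptic regularity, the unstable modes are exactly the pressures of the growing eigenfunctions of the linearized Euler equations in $L^2$. The last condition in Definition~\ref{def:mode} is the usual rule for crossing the critical layer.

Let $n=\nabla v/|\nabla v|$, let $\tau$ be a unit vector orthogonal to $n$, and set $v_{nn}=D^2v(n,n)$ and $v_{\tau\tau}=D^2v(\tau,\tau)$. On each level curve $\Gamma_h=\{v=h\}$ we define the quadratic form
\begin{equation}\label{Qdef}
 \cQ_h(q)\,=\,\oint_{\Gamma_h}\Bigl((v_{nn}+v_{\tau\tau})\,|\partial_\tau q|^2+k^2(v_{nn}-v_{\tau\tau})\,|q|^2\Bigr)\frac{\dd l}{|\nabla v|^3}\,,\qquad q\in H^1(\Gamma_h)\,.
\end{equation}
Our first result says that $\cQ_h$ plays the role that $v''$ has for planar flows.

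\begin{theorem}\label{thm1}
Let Assumption~\ref{Hyp} hold and let $k>0$. There is no unstable mode if either

{\rm(R)} the forms $\cQ_h$ are all nonnegative, or all nonpositive; or

{\rm(F)} there exists $h_*\in\RR$ such that $(h-h_*)\cQ_h\ge0$ for all $h$.

\noindent
In case {\rm(U)}, there is no neutral mode either if, in addition, $\cQ_h$ is definite for all $h$ (for all $h\neq h_*$ under condition {\rm(F)}).
\end{theorem}

Condition (R) holds for every $k$ if $v_{nn}\ge|v_{\tau\tau}|$ throughout $\Omega$, or if $v_{nn}\le-|v_{\tau\tau}|$ throughout $\Omega$. In particular, {\em an unstable or neutral mode requires a point where $|v_{nn}|\le|v_{\tau\tau}|$}. For planar flows, this is an inflection point, and (R), (F) are the conditions of Rayleigh and Fj{\o}rtoft. For axisymmetric flows, $\cQ_h$ is diagonal in the angular Fourier basis, and its sign is the one that enters the criterion of Batchelor and Gill \cite{BG}. The closest antecedent in the general case is Deguchi's condition on the critical curve \cite{De}, which should be compared with the relation $Q(c)=0$ obtained below for neutral modes. Here is an application in which no symmetry is assumed.

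\begin{corollary}\label{cor1}
Let $\Omega=\Omega_1\setminus\overline{\Omega}_0$, where $\Omega_0\Subset\Omega_1$ are smooth bounded convex domains of $\RR^2$. Let $v$ be the Couette flow driven by sliding the inner cylinder, that is, $\Delta v=0$ in $\Omega$, $v=1$ on $\partial\Omega_0$, and $v=0$ on $\partial\Omega_1$. Then there is no unstable mode, for any $k>0$.
\end{corollary}

We now turn to the viscous problem in case (U), and take $x\in\TT$, so that $k\in\NN^*$. We denote $\|f\|_{H^s_k}=\|(-\Delta_k)^{s/2}f\|_{L^2}$. The following is our main result.

\begin{theorem}\label{thm2}
Let $v$ satisfy {\rm(U)}. There exist positive constants $k_0,\nu_0,\delta,C$, depending only on $v$, with the following property. Let $k\in\NN^*$, and if $k<k_0$ assume that there is no unstable or neutral mode with wave number $k$. Then, for $0<\nu\le\nu_0$, every solution of \eqref{LNS} satisfies
\begin{gather}
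 \|U(t)\|_{L^2}\,\le\,Ck^{-2}\,\e^{-\delta\lambda_{\nu,k}t}\,\|U(0)\|_{H^3_k}\,,\qquad\hbox{where}\quad\lambda_{\nu,k}=\nu^{1/3}k^{2/3}\,,\label{decay}\\
 \int_0^\infty\e^{2\delta\lambda_{\nu,k}t}\,\|u(t)\cdot\nabla v\|_{H^{1/2}_k}^2\dd t\,\le\,Ck^{-5}\,\|U(0)\|_{H^3_k}^2\,.\label{damping}
\end{gather}
\end{theorem}

Estimate \eqref{decay} is enhanced dissipation at the rate of the passive scalar, and \eqref{damping} is inviscid damping of the velocity across the level curves, uniformly in $\nu$. The rate is optimal, and the conclusion fails if there is an unstable mode, see Section~\ref{ssec41}. Only the borderline case of neutral modes is thus left undecided. By Theorem~\ref{thm1}, the estimates hold for {\em all} $k$ if $|v_{nn}|>|v_{\tau\tau}|$ in $\Omega$. This condition puts no restriction on the shape of the level curves, see Example~\ref{ex1}.

Finally, we consider the full equations for a perturbation $U$ of $v(y)e_x$ in $\TT\times\Omega$,
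\begin{equation}\label{NS}
 \partial_tU+v\,\partial_xU+(U\cdot\nabla v)e_x+U\cdot\nabla U+\nabla P\,=\,\nu\Delta U\,,\qquad\dv U=0\,,
\end{equation}
where derivatives now act on $(x,y)$. We write $\bar U$ for the average of $U$ in $x$.

\begin{theorem}\label{thm3}
Let $v$ satisfy {\rm(U)} and have no unstable or neutral mode for any $k\in\NN^*$. If $\nu$ is small enough and $\epsilon:=\|U(0)\|_{H^3}\le\nu^5$, the solution of \eqref{NS} is global and satisfies
\[
 \|U(t)-\bar U(t)\|_{H^1}\,\le\,C\nu^{-1/2}\,\e^{-\delta\nu^{1/3}t/2}\,\epsilon\,,\qquad\|\bar U(t)\|_{L^2}\,\le\,C\nu^{-1}\epsilon\,,\qquad t\ge0\,.
\]
\end{theorem}

The paper is organized as follows. In Section~\ref{sec2} we transform \eqref{Hock} into a Rayleigh equation with operator coefficients, and deduce Theorem~\ref{thm1}. In Section~\ref{sec3} we reduce \eqref{LNS} to two scalar equations and construct an energy that decays, up to an error at low frequencies. This error is controlled in Section~\ref{sec4} by a resolvent estimate, which completes the proof of Theorem~\ref{thm2}. Theorem~\ref{thm3} is proved in Section~\ref{sec5}, and Section~\ref{sec6} discusses the scope of the results. Appendix~\ref{secA} contains the proof of a lemma on weighted spaces.

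\section{The inviscid problem}\label{sec2}

We parametrize one level curve of $v$ by $s\in\TT$, and transport this parameter by the flow of $\nabla v/|\nabla v|^2$. Together with $h=v(y)$, this defines orthogonal coordinates $(h,s)\in I\times\TT$ on $\Omega$. The interval $I$ is bounded in case (B), and $I=\RR$ in case (U). The Euclidean metric reads $g^{-2}{\rm d}h^2+\ell^2{\rm d}s^2$, where $g=|\nabla v|$ and $\ell=|\partial_sy|$. Since $\partial_h=g^{-1}n\cdot\nabla$ and $\dv n=v_{\tau\tau}/g$, we have
\begin{equation}\label{geom}
 \partial_h\log g\,=\,v_{nn}/g^2\,,\qquad\partial_h\log\ell\,=\,v_{\tau\tau}/g^2\,.
\end{equation}
In case (U), all derivatives of $\nabla v/|\nabla v|^2$ are integrable along its trajectories, uniformly in $s$. By Gronwall's lemma, the change of coordinates and its inverse have bounded derivatives of all orders, and $g^{\pm1},\ell^{\pm1}\in C^\infty_b$. Sobolev spaces are therefore the same in both coordinate systems.

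In this section we regard functions on $\Omega$ as functions of $h$ with values in $L^2(\TT)$. The scalar product of $L^2(\TT)$ is $(\cdot,\cdot)$, and a prime denotes $\partial_h$. Then $\nabla v\cdot\nabla p=g^2p'$ and
\[
 \frac{\ell}{g}\,\Delta_kp\,=\,(Bp')'-Tp\,,\qquad\hbox{where}\quad B=g\ell\,,\quad T=-\partial_s\,\frac1{g\ell}\,\partial_s+k^2\,\frac{\ell}{g}\,.
\]
For each $h$, the operator $T$ is self-adjoint and positive, and $G=T^{-1}$ maps $H^{j-1}(\TT)$ onto $H^{j+1}(\TT)$. These operators commute with functions of $h$. Differentiating $T$ with the help of \eqref{geom}, and using $\partial_\tau=\ell^{-1}\partial_s$ and ${\rm d}l=\ell\dd s$, we find $(T'q,q)=-\cQ_h(q)$. As $G'=-GT'G$, this gives
\begin{equation}\label{Gprime}
 (G'\psi,\psi)\,=\,\cQ_h(G\psi)\,,\qquad\psi\in L^2(\TT)\,.
\end{equation}

\begin{proposition}\label{prop:Ray}
Let $p$ be an unstable or neutral mode, and define $\psi=\frac{\ell}{2g}\Delta_kp\in H^1(\Omega)$. Then
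\begin{gather}
 Bp'=(h-c)\psi\,,\qquad Tp=(h-c)\psi'-\psi\,,\label{first}\\
 (h-c)\bigl[(G\psi')'-B^{-1}\psi\bigr]\,=\,G'\psi\,.\label{Ray}
\end{gather}
Moreover, if $Q(h)=\cQ_h(G\psi(h))$ and $E=\int_I\bigl((G\psi',\psi')+(B^{-1}\psi,\psi)\bigr)\dd h$, then
\begin{equation}\label{ident}
 E+\lim_{\varepsilon\downarrow0}\int_I\frac{Q(h)}{h-c-i\varepsilon}\dd h\,=\,0\,.
\end{equation}
\end{proposition}

\begin{proof}
The first relation in \eqref{first} is \eqref{Hock} multiplied by $\ell/2g$. It shows that $\psi=0$ on $\partial\Omega$ in case (B). Inserting it into $2\psi=(Bp')'-Tp$ gives the second relation. Thus $p=(h-c)G\psi'-G\psi$, and
\[
 (h-c)B^{-1}\psi\,=\,p'\,=\,(h-c)(G\psi')'+G\psi'-G\psi'-G'\psi\,,
\]
which is \eqref{Ray}. Let $Z=(G\psi')'-B^{-1}\psi\in H^{-1}(I;L^2(\TT))$. The duality product of $Z$ with $\psi$ is $-E$. By \eqref{Gprime}, identity \eqref{ident} follows if we show that
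\begin{equation}\label{Zlim}
 Z\,=\,\lim_{\varepsilon\downarrow0}\,(h-c-i\varepsilon)^{-1}(h-c)Z\qquad\hbox{in }H^{-1}(I;L^2(\TT))\,.
\end{equation}
This is clear if $\Im c>0$. For a neutral mode, we have $\Delta_k(2g\psi/\ell)=(h-c-i0)^{-1}f$ with $f\in H^1(\Omega)$. Hence $\psi''$ is the sum of $(h-c-i0)^{-1}f\ell/(2g^3)$ and an element of $L^2(\RR;H^{-1}(\TT))$. Consequently $Z=(h-c-i0)^{-1}F+b$, with $F\in H^1(\RR;L^2(\TT))$ and $b\in L^2(\RR;L^2(\TT))$. The first term satisfies \eqref{Zlim} by definition, and the second one by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $E=0$, then $\psi=0$, and $p=0$ by \eqref{first}. Assume first that $\Im c>0$. The imaginary and real parts of \eqref{ident} give
\[
 \int_I\frac{Q(h)}{|h-c|^2}\dd h\,=\,0\,,\qquad E+\int_I\frac{(h-h_*)\,Q(h)}{|h-c|^2}\dd h\,=\,0\quad\hbox{for every }h_*\in\RR\,.
\]
Under (R), the first relation forces $Q=0$, hence $E=0$. Under (F), the second one gives $E=0$. So there is no unstable mode.

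Now let $p$ be a neutral mode. If (F) holds and $c=h_*$, the real part of \eqref{ident} again gives $E=0$. In all other cases $\cQ_c$ is definite. The function $Q$ is real, integrable and H\"older continuous, so the imaginary part of \eqref{ident} reads $\pi Q(c)=0$. Therefore $\psi(c)=0$, and $\varphi=\psi/(h-c)$ belongs to $L^2$ by Hardy's inequality. Let $J(h)=\Re(\varphi,p)$. For $h\neq c$ we deduce from \eqref{first} that
\[
 J'\,=\,\frac{(Tp,p)}{(h-c)^2}+(h-c)^2(B^{-1}\varphi,\varphi)\,\ge\,0\,,\qquad\frac{J}{h-c}\,=\,\Re\bigl(\varphi,G(\psi'-\varphi)\bigr)\in L^1(\RR)\,.
\]
The second property implies that $J$ tends to zero along suitable sequences converging to $c^\pm$ and to $\pm\infty$. Being monotone on either side of $c$, the function $J$ vanishes identically. Thus $(Tp,p)=0$, and $p=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The capacitary potential of a convex ring has no critical point, and its level curves bound convex sets \cite{Le}. On the boundary, $\nabla v\neq0$ by Hopf's lemma. Thus (B) holds and $v_{\tau\tau}\le0$. Since $\Delta v=0$, we have $v_{nn}=|v_{\tau\tau}|$, and (R) is satisfied.
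\end{proof}

\begin{example}\label{ex1}
Let $\tilde v$ be any function satisfying (U), and let $v=F\circ\tilde v$, where $F'(h)=\exp(M\arctan h)$. Then $v$ satisfies (U), has the same level curves as $\tilde v$, and
\[
 v_{nn}-|v_{\tau\tau}|\,=\,F'(\tilde v)\Bigl(\frac{M|\nabla\tilde v|^2}{1+\tilde v^2}+\tilde v_{nn}-|\tilde v_{\tau\tau}|\Bigr)\,.
\]
This is positive everywhere if $M$ is large. So Theorems~\ref{thm2} and \ref{thm3} apply unconditionally to flows with arbitrarily wavy level curves.
\end{example}

\section{Energy estimates}\label{sec3}

From now on we assume (U), take $k\in\NN^*$, and write $\lambda=\lambda_{\nu,k}$. Constants are independent of $k$ and $\nu$ unless otherwise stated. System \eqref{LNS} preserves the Schwartz class $\cS$ of $\RR\times\TT$, as follows from the usual weighted energy estimates. By density, it suffices to prove Theorem~\ref{thm2} for such solutions.

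\subsection{Reduction to two scalar equations}
We orient $\tau$ in the direction of increasing $s$ and introduce
\[
 w=u\cdot\nabla v\,,\qquad\sigma=g\,u\cdot\tau\,,\qquad\omega=\Delta_kw\,.
\]
A multiple of $w$ is used in \cite{WZ,CWZ3} for flows close to the Couette flow. The pair $(\omega,\sigma)$ determines $u$, and also $u_0$, because
\begin{equation}\label{u0}
 -iku_0\,=\,\dv u\,=\,\frac g\ell\Bigl(\partial_h\frac{\ell w}{g}+\partial_s\frac{\sigma}{g^2}\Bigr)\,.
\end{equation}
Taking the divergence in \eqref{LNS} gives $\Delta_kp=-2ikw$, so that $p=-2ik\Delta_k^{-2}\omega$. The key observation is the identity
\begin{equation}\label{Kid}
 \Delta_k\bigl[(v-c)\Delta_kp-2\nabla v\cdot\nabla p\bigr]\,=\,(v-c+K)\Delta_k^2p\,,
\end{equation}
in which the third-order derivatives of $p$ cancel, so that
\[
 K\,=\,(\Delta v)\,\Delta_k^{-1}-\bigl(4\,D^2v:D^2+2\,\nabla\Delta v\cdot\nabla\bigr)\Delta_k^{-2}
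\]
is an operator of order $-2$. Its coefficients tend to zero as $|y_1|\to\infty$.

We take the scalar product of the equation for $u$ with $\nabla v$ and with $g\tau$. In the first relation we write $ikvw+\nabla v\cdot\nabla p=-\frac12(v\Delta_kp-2\nabla v\cdot\nabla p)$, apply $\Delta_k$, and use \eqref{Kid}. In the coordinates $(h,s)$, the result is
\begin{equation}\label{sys}
\begin{aligned}
 \partial_t\omega+ikh\,\omega-\nu\Delta_k\omega&\,=\,-ikK\omega+\nu\Delta_k\bigl(D_1\Delta_k^{-1}\omega+D_2\sigma\bigr)\,,\\
 \partial_t\sigma+ikh\,\sigma-\nu\Delta_k\sigma&\,=\,2ik\,\frac g\ell\,\partial_s\Delta_k^{-2}\omega+\nu\bigl(D_3\Delta_k^{-1}\omega+D_4\sigma\bigr)\,.
\end{aligned}
\end{equation}
The $D_j$ come from commuting $\Delta$ with the vector fields $\nabla v$ and $g\tau$. They are first-order differential operators with $C^\infty_b$ coefficients, independent of $k$ and $\nu$. We write \eqref{sys} as $\partial_tX+\cL X=0$, where $X=(\omega,\sigma)$.

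\subsection{Choice of the weights}
The difficulty in \eqref{sys} is the third-order term $\nu\Delta_kD_2\sigma$, which is absent for planar flows. It is of size one at the dissipative frequency $\nu^{-1/3}$, and it acts during a time $\nu^{-1/3}$, so it cannot be treated as a small perturbation. We exploit the fact that transport moves the frequency dual to $h$ in one direction only, and use a weight that decreases along that motion. This idea underlies the radial estimates of microlocal analysis \cite{DZ,GZ}. The bounded factor $\rho$ below is of a type familiar from the study of the Couette flow \cite{BGM,BVW}.

Let $(\eta,\zeta)\in\RR\times\ZZ$ be the Fourier variables dual to $(h,s)$. Given a constant $A\ge1$ and $\nu\le A^{-3}$, we set $\Xi=(k/\nu)^{1/3}\ge A$ and
\[
 \kappa=(A^2+k^2+\zeta^2)^{1/2}\,,\qquad\Lambda=(\kappa^2+\eta^2)^{1/2}\,,\qquad\mu=\Lambda+\eta\,,\qquad\rho=\e^{\arctan(\eta/\Xi)}\,.
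\]
Since $\mu(\Lambda-\eta)=\kappa^2$, we have
\begin{equation}\label{mu}
 \frac{\kappa^2}{2\Lambda}\le\mu\le2\Lambda\,,\qquad\partial_\eta\log\mu=\frac1\Lambda\,,\qquad\partial_\eta\log(\mu\Lambda)=\frac{\mu}{\Lambda^2}\ge\frac{\kappa^2}{2\Lambda^3}\,.
\end{equation}
A {\em weight} is a product $m$ of powers of $\kappa,\Lambda,\mu,\rho$ with exponents in $[-5,5]$. We denote by $H_m$ the Hilbert space with norm $\|f\|_m=\|m\hat f\|_{L^2(\RR\times\ZZ)}$ and scalar product $\langle\cdot,\cdot\rangle_m$. The following lemma, proved in Appendix~\ref{secA}, fixes the value of $A$.

\begin{lemma}\label{lem:w}
There exist $A\ge1$, $c_0\in(0,1]$ and $C>0$ such that, for all $k\in\NN^*$, all $\nu\le A^{-3}$, all weights $m$ and all $f\in\cS$:

{\rm(a)} $\|af\|_m\le C_a\|f\|_m$ for every $a\in C^\infty_b$;

{\rm(b)} $-\Re\langle\Delta_kf,f\rangle_m\ge c_0\|f\|_{m\Lambda}^2-A^2\|f\|_m^2$;

{\rm(c)} $\|\Delta_k^{-1}f\|_{m\Lambda^2}\le C\|f\|_m$.
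\end{lemma}

We set $m_1=\rho\mu$ and $m_2=\rho\mu\Lambda$, and we equip $\cH=H_{m_1}\times H_{m_2}$ with the norm
\[
 \|X\|^2\,=\,\|\omega\|_{m_1}^2+\beta^2\|\sigma\|_{m_2}^2\,,
\]
where $\beta\ge1$ is a constant to be chosen. This norm is well matched to \eqref{decay}. Indeed, $\mu\le2\Lambda$ bounds it from above. Conversely, \eqref{mu} and Lemma~\ref{lem:w}(c) give $\|w\|_{\kappa^2\Lambda}+\|\sigma\|_{\kappa^2}\le C\|X\|$, which controls $u$, and also $u_0$ through \eqref{u0}. In this way we obtain
\begin{equation}\label{equiv}
 k^2\|U\|_{L^2}\le C\|X\|\,,\qquad\|X\|\le C\|U\|_{H^3_k}\,,\qquad k^2\|w\|_{H^{1/2}_k}\le C\|\omega\|_{m_1\Lambda^{-1/2}}\,.
\end{equation}
Given $R>0$, let $\Pi$ be the orthogonal projection in $\cH$ that maps $(\omega,\sigma)$ to $(\mathbf 1_{\{\Lambda<R\}}\omega,0)$, where the indicator acts as a Fourier multiplier.

\begin{proposition}\label{prop:en}
There exist $\beta,R,\nu_0>0$ such that, with $\delta=c_0/8$, for all $k\in\NN^*$, all $\nu\le\nu_0$ and all $X\in\cS^2$,
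\begin{equation}\label{energy}
 \Re\langle\cL X,X\rangle\,\ge\,2\delta\lambda\|X\|^2+\frac k2\,\|\omega\|_{m_1\Lambda^{-1/2}}^2-Rk\,\|\Pi X\|^2\,.
\end{equation}
\end{proposition}

\begin{proof}
Multiplication by $ikh$ corresponds to $-k\partial_\eta$ on the Fourier side. Hence $\Re\langle ikhf,f\rangle_m$ is the integral of $k(\partial_\eta\log m)|m\hat f|^2$. Since $\lambda=k/\Xi=\nu\Xi^2$, distinguishing $|\eta|\le\Xi$ and $|\eta|>\Xi$ shows that
\[
 k\,\partial_\eta\log\rho+\frac{c_0}2\,\nu\Lambda^2\,\ge\,\frac{k\,\Xi}{\Xi^2+\eta^2}+\frac{c_0}{2}\,\nu\eta^2\,\ge\,\frac{c_0\lambda}2\,.
\]
By \eqref{mu} and Lemma~\ref{lem:w}(b), the operator $ikh-\nu\Delta_k$ therefore contributes to $\Re\langle\cL X,X\rangle$ at least
\begin{equation}\label{good}
 \Bigl(\frac{c_0\lambda}2-\nu A^2\Bigr)\|X\|^2+\frac{c_0\nu}2\Bigl(\|\omega\|_{m_1\Lambda}^2+\beta^2\|\sigma\|_{m_2\Lambda}^2\Bigr)+k\|\omega\|_{m_1\Lambda^{-1/2}}^2+\frac{k\beta^2}2\|\sigma\|_{m_2\kappa\Lambda^{-3/2}}^2\,.
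\end{equation}
We estimate the four terms in the right-hand side of \eqref{sys} using Lemma~\ref{lem:w}(a), (c) and the relation $m_2=m_1\Lambda$. With a constant $C$ independent of $\beta$, we find
\begin{align*}
 k\,|\langle K\omega,\omega\rangle_{m_1}|&\le Ck\,\|\omega\|_{m_1\Lambda^{-1}}^2\,,\\
 \nu\,|\langle\Delta_k(D_1\Delta_k^{-1}\omega+D_2\sigma),\omega\rangle_{m_1}|&\le C\nu\bigl(\|\omega\|_{m_1}+\|\sigma\|_{m_2\Lambda}\bigr)\|\omega\|_{m_1\Lambda}\,,\\
 2k\beta^2\,|\langle g\ell^{-1}\partial_s\Delta_k^{-2}\omega,\sigma\rangle_{m_2}|&\le Ck\beta^2\,\|\omega\|_{m_1\Lambda^{-3/2}}\,\|\sigma\|_{m_2\kappa\Lambda^{-3/2}}\,,\\
 \nu\beta^2\,|\langle D_3\Delta_k^{-1}\omega+D_4\sigma,\sigma\rangle_{m_2}|&\le C\nu\beta^2\bigl(\|\omega\|_{m_1}+\|\sigma\|_{m_2\Lambda}\bigr)\|\sigma\|_{m_2}\,.
\end{align*}
In the third line it is essential that the derivative is tangential, so that it costs a factor $\kappa$ rather than $\Lambda$.

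We first fix $\beta$ so large that the product $C\nu\|\sigma\|_{m_2\Lambda}\|\omega\|_{m_1\Lambda}$ is absorbed by half of the second term in \eqref{good}. By Young's inequality, the other viscous terms are absorbed by the remaining half, up to an error $C\nu\|X\|^2$. As $\nu\le\nu^{2/3}\lambda$, this error and the term $\nu A^2\|X\|^2$ add up to at most $c_0\lambda\|X\|^2/4$ if $\nu_0$ is small. The third line is absorbed by the last term in \eqref{good}, up to $Ck\|\omega\|_{m_1\Lambda^{-1}}^2$. Altogether,
\[
 \Re\langle\cL X,X\rangle\,\ge\,2\delta\lambda\|X\|^2+k\|\omega\|_{m_1\Lambda^{-1/2}}^2-C_1k\|\omega\|_{m_1\Lambda^{-1}}^2\,.
\]
Taking $R=2C_1$, we have $C_1\Lambda^{-2}\le\frac12\Lambda^{-1}+R\,\mathbf 1_{\{\Lambda<R\}}$, and \eqref{energy} follows.
\end{proof}

If $k\ge R$, then $\Pi=0$, and \eqref{energy}, \eqref{equiv} already give Theorem~\ref{thm2}. We therefore take $k_0=R$.

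\section{Resolvent estimates}\label{sec4}

We now fix one of the finitely many integers $k<R$, and assume that there is no unstable or neutral mode with that wave number. By \eqref{energy}, the evolution extends to a strongly continuous semigroup in $\cH$, whose generator we still denote by $-\cL$. The space $\cS^2$ is dense and invariant, hence a core, so that \eqref{energy} holds on the domain of $\cL$. The damped operator $\cL_0=\cL+Rk\Pi$ satisfies \eqref{energy} without the last term. In particular
\[
 M(z)\,=\,Rk\,\Pi(\cL_0+z)^{-1}\Pi\,,\qquad\Re z>-2\delta\lambda\,,
\]
is an analytic family of operators on the range of $\Pi$, with $\|M(z)\|\le Rk/(\Re z+2\delta\lambda)$. We shall prove that $1-M(z)$ is uniformly invertible, by a compactness argument in the spirit of the two-dimensional theory \cite{Jia,CWZ2}.

We use the following formula twice. If $(h-c)\omega=f$, then $i\partial_\eta\hat\omega-c\hat\omega=\hat f$, so that for each $\zeta$
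\begin{equation}\label{ODE}
 \hat\omega(\eta,\zeta)\,=\,\e^{ic(\eta_*-\eta)}\,\hat\omega(\eta_*,\zeta)+i\int_\eta^{\eta_*}\e^{ic(\eta'-\eta)}\hat f(\eta',\zeta)\dd\eta'\,,\qquad\eta\le\eta_*\,.
\end{equation}
Note also that $\mu\Lambda^{-1/2}\ge\frac12\Lambda^{-3/2}$ everywhere, and $\mu\Lambda^{-1/2}\ge\Lambda^{1/2}$ for $\eta\ge0$.

\begin{lemma}\label{lem:uniq}
If $\Im c\ge0$ and $\omega\in H_{\mu\Lambda^{-1/2}}$ satisfies $(h-c+K)\omega=0$, then $\omega=0$.
\end{lemma}

\begin{proof}
The function $f=-K\omega$ belongs to $H_{\mu\Lambda^{3/2}}$. Thus $f\in H^{1/2}$, and $\Lambda^{5/2}\hat f$ is square integrable on $\{\eta\ge0\}$. Since $\hat\omega(\cdot,\zeta)\in L^2(0,\infty)$, we can let $\eta_*\to\infty$ in \eqref{ODE} along a sequence on which $\hat\omega$ tends to zero. This gives
\begin{equation}\label{out}
 \hat\omega(\eta,\zeta)\,=\,i\int_\eta^\infty\e^{ic(\eta'-\eta)}\hat f(\eta',\zeta)\dd\eta'\,.
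\end{equation}
By Schwarz's inequality, $\|\hat\omega(\eta,\cdot)\|_{\ell^2}\le C(1+|\eta|)^{1/4}$. Hence $\omega\in H^{-1}$, so that $f\in H^1$ and $p:=\Delta_k^{-2}\omega\in H^3$. For real $c$, the right-hand side of \eqref{out} is the Fourier transform of $(h-c-i0)^{-1}f$. Finally, $\Delta_k$ is injective on tempered distributions, so $p$ solves \eqref{Hock} by \eqref{Kid}. If it were nonzero, $p$ would be an unstable or neutral mode.
\end{proof}

\begin{proposition}\label{prop:res}
If $\nu$ is small enough and $\Re z\ge-\delta\lambda$, the operator $1-M(z)$ is invertible, and the norm of its inverse is bounded independently of $\nu$ and $z$.
\end{proposition}

\begin{proof}
It suffices to prove a uniform bound $\|F\|\le C\|(1-M(z))F\|$. Indeed, the set of points of the half-plane where $1-M(z)$ is invertible is then open and closed, and it contains all $z$ with large real part.

If the bound fails, there exist $\nu_j\to0$, $z_j$ with $\Re z_j\ge-\delta\lambda_j$, and $F_j=\Pi F_j$ with $\|F_j\|=1$, such that $(1-M(z_j))F_j\to0$. Here all operators and norms correspond to $\nu=\nu_j$. The norms are uniformly equivalent, because $\rho$ is bounded above and below. Let $X_j=(\omega_j,\sigma_j)=Rk(\cL_0+z_j)^{-1}F_j$. Then
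\begin{equation}\label{seq}
 \|\Pi X_j\|\to1\,,\qquad(\cL+z_j)X_j\,=\,Rk\,(F_j-\Pi X_j)\to0\quad\hbox{in }\cH\,.
\end{equation}
The energy inequality for $\cL_0$ gives
\[
 (\Re z_j+2\delta\lambda_j)\|X_j\|^2+\frac k2\|\omega_j\|_{m_1\Lambda^{-1/2}}^2\,\le\,Rk\,\|\Pi X_j\|\,\le\,C\,.
\]
Thus $\Re z_j\le C$, the sequence $\omega_j$ is bounded in $H_{\mu\Lambda^{-1/2}}\subset H^{-3/2}$, and $\nu_j\|X_j\|\le C\nu_j\lambda_j^{-1/2}\to0$. The viscous terms in the first equation of \eqref{sys} are bounded in $H_{\mu\Lambda^{-2}}\subset H^{-3}$ by $C\nu_j\|X_j\|$. Writing $z_j=-ikc_j$, we deduce from \eqref{seq} that
\[
 (h-c_j+K)\omega_j\to0\quad\hbox{in }H^{-3}\,,\qquad-o(1)\le\Im c_j\le C\,.
\]
Since its coefficients vanish at infinity, $K$ is compact from $H^{-3/2}$ to $L^2$. Passing to a subsequence, we have $\omega_j\rightharpoonup\omega$ in $H_{\mu\Lambda^{-1/2}}$, and
\[
 f_j:=(h-c_j)\omega_j\,\longrightarrow\,f:=-K\omega\quad\hbox{in }H^{-3}\,.
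\]
We can also assume that either $|\Re c_j|\to\infty$, or $c_j$ converges to some $c$ with $\Im c\ge0$. In the latter case $(h-c+K)\omega=0$, so that $f=0$ by Lemma~\ref{lem:uniq}.

Fix $\zeta$ with $|\zeta|<R$, and $L>R$. Since $\int_L^{2L}\eta\,|\hat\omega_j(\eta,\zeta)|^2\dd\eta\le C$, there exists $\eta_j\in[L,2L]$ with $|\hat\omega_j(\eta_j,\zeta)|\le C/L$, where $C$ does not depend on $L$. We apply \eqref{ODE} to $\omega_j$, with $\eta_*=\eta_j$ and $|\eta|\le R$. The exponentials are bounded by $1+o(1)$, and $\hat f_j\to\hat f$ in $L^2_{\rm loc}$. The integral therefore tends to zero uniformly in $\eta$, either because $f=0$ or by the Riemann-Lebesgue lemma. Hence
\[
 \limsup_{j\to\infty}\ \sup_{|\eta|\le R}|\hat\omega_j(\eta,\zeta)|\,\le\,C/L\,.
\]
As $L$ is arbitrary and only finitely many $\zeta$ are involved, $\Pi X_j\to0$. This contradicts \eqref{seq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
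It remains to treat the case $k<R$. Let $Y(t)=\Pi X(t)$ and $Y_0(t)=\Pi\,\e^{-t\cL_0}X(0)$. Since $\|\Pi X\|^2\le R\|\omega\|_{m_1\Lambda^{-1/2}}^2$, the energy inequality for $\cL_0$ yields
\[
 \int_0^\infty\e^{2\delta\lambda t}\,\|Y_0(t)\|^2\dd t\,\le\,R\,\|X(0)\|^2\,.
\]
By Duhamel's formula, the Laplace transforms of $Y$ and $Y_0$ satisfy $(1-M(z))\tilde Y(z)=\tilde Y_0(z)$ when $\Re z$ is large. Proposition~\ref{prop:res} shows that $\tilde Y$ extends analytically to $\Re z>-\delta\lambda$, with $\|\tilde Y(z)\|\le C\|\tilde Y_0(z)\|$. By the Paley-Wiener theorem,
\[
 \int_0^\infty\e^{2\delta\lambda t}\,\|\Pi X(t)\|^2\dd t\,\le\,C\,\|X(0)\|^2\,.
\]
Inserting this bound into \eqref{energy}, we arrive at
\begin{equation}\label{final}
 \sup_{t\ge0}\,\e^{2\delta\lambda t}\|X(t)\|^2+k\int_0^\infty\e^{2\delta\lambda t}\|\omega(t)\|_{m_1\Lambda^{-1/2}}^2\dd t\,\le\,C\,\|X(0)\|^2\,.
\end{equation}
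In view of \eqref{equiv}, this gives \eqref{decay} and \eqref{damping}.
\end{proof}

\subsection{A comment on optimality}\label{ssec41}

We fix $k$ and show first that the power of $\nu$ in \eqref{decay} cannot be improved. If $\phi\in\cS$ is nonzero, then $X^E(t)=(0,\e^{-ikht}\phi)$ solves \eqref{sys} for $\nu=0$. For $\nu>0$ we have
\[
 \|(\partial_t+\cL)X^E\|\,\le\,C\nu\,\|\e^{-ikht}\phi\|_{\mu\Lambda^3}\,\le\,C\nu(1+t)^2\,,
\]
because $\mu\Lambda\le\kappa^2$ for $\eta\le0$. By \eqref{final} and Duhamel's formula, the viscous solution with the same initial data stays within $C\nu(1+t)^3$ of $X^E$. Its $L^2$ norm is therefore bounded from below up to a time of order $\nu^{-1/3}$.

Next, suppose that there is an unstable mode, and let $z_0=-ikc$, so that $\Re z_0>0$. The transverse velocity obeys $\partial_tu+(ikv-\nu\Delta_k)u=\cC u$, where $\cC u=2ik\nabla\Delta_k^{-1}(u\cdot\nabla v)$ is bounded from $L^2$ to $H^1$. For $\Re z>0$, let $N_\nu(z)=(z+ikv-\nu\Delta_k)^{-1}\cC$. The operator $N_0(z)$ is compact in $L^2$, because $|v|\to\infty$ at infinity. It is analytic in $z$ and small for large $\Re z$, and $1-N_0(z_0)$ is not injective. Moreover
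\[
 N_\nu(z)-N_0(z)\,=\,\nu\,(z+ikv-\nu\Delta_k)^{-1}\Delta_kN_0(z)\,=\,O(\nu^{1/2})
\]
in norm, locally uniformly in $z$, since the resolvent has norm $O(\nu^{-1/2})$ from $H^{-1}$ to $L^2$. By the operator version of Rouch\'e's theorem \cite{GS}, $1-N_\nu(z_\nu)$ fails to be injective for some $z_\nu\to z_0$. So \eqref{LNS} has exponentially growing solutions for all small $\nu$.

\section{Nonlinear stability}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Local existence in $H^3$ is standard. Let $t_*$ be the largest time such that $\|U\|_{H^3}\le\nu^{12/5}$ on $[0,t_*)$. All estimates below hold on that interval. We write $U'=U-\bar U$.

\smallskip\noindent{\bf 1.} {\em The oscillating part.} Let $S(t)$ be the linearized evolution on divergence-free fields with zero average in $x$. Since $\nabla v\in C^\infty_b$, its trajectories satisfy
\begin{equation}\label{Hj}
 \frac{\rm d}{{\rm d}t}\|U\|_{H^j}^2+2\nu\|\nabla U\|_{H^j}^2\,\le\,C\|U\|_{H^j}^2\,,\qquad 0\le j\le3\,.
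\end{equation}
For $t\le2$, the operator $S(t)$ is thus bounded in $H^j$, and $\|S(t)\|_{L^2\to H^j}\le C(\nu t)^{-j/2}$. Summing \eqref{decay} over $k$, we also have $\|S(t)\|_{H^3\to L^2}\le C\e^{-\delta\nu^{1/3}t}$. Writing $S(t)=S(1)S(t-2)S(1)$ for $t\ge2$, we obtain
\[
 \|S(t)\|_{H^3\to H^1}\le C\nu^{-1/2}\e^{-\delta\nu^{1/3}t}\,,\qquad\|S(t)\|_{L^2\to H^1}\le C\nu^{-2}(1+t^{-1/2})\,\e^{-\delta\nu^{1/3}t}\,.
\]
Moreover $\|(U\cdot\nabla U)'\|_{L^2}\le C\|U\|_{H^3}\|U'\|_{H^1}$. For $t_1<t_*$, let $W$ be the supremum of $\e^{\delta\nu^{1/3}t/2}\|U'(t)\|_{H^1}$ over $[0,t_1]$. Duhamel's formula gives
\[
 W\,\le\,C\nu^{-1/2}\epsilon+C\nu^{-2}\,\nu^{-1/3}\,\nu^{12/5}\,W\,.
\]
As $12/5>7/3$, we deduce that $W\le C\nu^{-1/2}\epsilon$ if $\nu$ is small. Consequently the Reynolds force $F=\overline{U'\cdot\nabla U'}$ is bounded by $C\epsilon$ in $L^\infty_tL^2$ and in $L^1_tL^2$.

\smallskip\noindent{\bf 2.} {\em The average.} Write $\bar U=(\bar u_0,\bar u)$ and $F=(F_0,F_\perp)$. The field $\bar u$ solves the two-dimensional Navier-Stokes equations with force $-F_\perp$, so that
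\[
 \sup_t\|\bar u\|_{L^2}^2+\nu\int\|\nabla\bar u\|_{L^2}^2\dd t\,\le\,C\epsilon^2\,.
\]
Let $[\,\cdot\,]$ denote the average in $y_2$. Since $\dv\bar u=0$, we have $[\bar u_1]=0$, hence $\|\bar u_1\|_{L^2}\le\|\nabla\bar u\|_{L^2}$. The streamwise component obeys
\[
 \partial_t\bar u_0+\bar u\cdot\nabla(v+\bar u_0)\,=\,\nu\Delta\bar u_0-F_0\,.
\]
The gradient of $v+\bar u_0$ is bounded. By Poincar\'e's inequality in $y_2$, the function $b=\bar u_0-[\bar u_0]$ therefore satisfies $\frac{\rm d}{{\rm d}t}\|b\|_{L^2}+\nu\|b\|_{L^2}\le C\epsilon$, so that $\|b\|_{L^2}\le C\epsilon/\nu$. Finally,
\[
 (\partial_t-\nu\partial_1^2)[\bar u_0]\,=\,-\partial_1\bigl[\bar u_1(v-[v]+b)\bigr]-[F_0]\,,
\]
where $v-[v]+b$ is bounded. Hence $\|[\bar u_0]\|_{L^2}^2\le C\epsilon^2+C\nu^{-1}\int\|\bar u_1\|_{L^2}^2\dd t\le C\epsilon^2/\nu^2$. Together with Step~1, this shows that $\|U\|_{L^2}\le C\epsilon/\nu$.

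\smallskip\noindent{\bf 3.} {\em Conclusion.} As long as $\|U\|_{H^3}\le1$, inequality \eqref{Hj} with $j=3$ also holds for \eqref{NS}. By interpolation between $L^2$ and $H^4$, it implies
\[
 \frac{\rm d}{{\rm d}t}\|U\|_{H^3}^2+\|U\|_{H^3}^2\,\le\,C\nu^{-3}\|U\|_{L^2}^2\,.
\]
Thus $\|U\|_{H^3}\le C\nu^{-5/2}\epsilon\le C\nu^{5/2}$, which is less than $\frac12\nu^{12/5}$ if $\nu$ is small. It follows that $t_*=\infty$, and the stated bounds were obtained in Steps~1 and 2.
\end{proof}

\section{Conclusions}\label{sec6}

For parallel flows without critical points, the two-dimensional stability theory has a three-dimensional counterpart that requires neither symmetry nor smallness. Two exact cancellations make this possible. The first turns the pressure equation into the Rayleigh equation \eqref{Ray}, in which the curvature of the profile becomes an operator acting along each level curve. The second, identity \eqref{Kid}, shows that the Euler dynamics of $\Delta_k(u\cdot\nabla v)$ is a compact perturbation of the transport of a passive scalar.

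Our results have definite limits. The viscous theorems are proved without walls, and they say nothing about instabilities caused by no-slip boundary layers. In particular, Corollary~\ref{cor1} is a purely inviscid statement. The Taylor dispersion regime $|k|\ll\nu$ is not covered. Neither are profiles with critical points, which are allowed in \cite{CZG}. Near a nondegenerate critical point, $K$ and $v-c$ have the same scaling, and our compactness argument breaks down. Finally, the flow in Theorem~\ref{thm3} is maintained by a force of size $O(\nu)$, and the exponent $5$ is surely far from optimal. For the Couette flow, perturbations of size proportional to $\nu$ are allowed \cite{WZ}.

\appendix

\section{Weighted estimates}\label{secA}

\begin{proof}[Proof of Lemma~\ref{lem:w}]
For (a) and (b) we allow exponents in $[-6,6]$, and we regard $m$ as a function of $\xi=(\eta,\zeta)\in\RR^2$. We have $\partial_\eta\log\mu=1/\Lambda$ and $\partial_\zeta\log\mu=\zeta\kappa^{-2}(1-\eta/\Lambda)$. These formulas, their analogues for $\kappa,\Lambda,\rho$, and the inequality $\Xi\ge A$ show that
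\[
 |\partial_\eta\log m|\le\frac{C}{(A^2+\eta^2)^{1/2}}\,,\qquad|\partial_\zeta\log m|\le\frac{C}{(A^2+\zeta^2)^{1/2}}\,,\qquad|\partial^\alpha\log m|\le\frac{C_\alpha}{A^{|\alpha|}}\quad(\alpha\neq0)\,,
\]
with constants independent of $A,k,\nu$. Integrating the first two bounds along the axes gives $m(\xi)\le m(\xi')(1+|\xi-\xi'|/A)^N$ for some fixed $N$. Thus $m(A\,\cdot)^{\pm1}$ are order functions that belong to their own symbol classes, uniformly in all parameters. The composition and $L^2$ boundedness theorems of the semiclassical calculus with parameter $1/A$ \cite[Chapter~4 and Section~5.3]{Zw} give, for $a\in C^\infty_b$,
\begin{equation}\label{comm}
 \|m(D)\,a\,m(D)^{-1}-a\|_{L^2\to L^2}\,\le\,C_a/A\,.
\end{equation}
This proves (a).

Next, $\Delta=\partial_hg^2\partial_h+\partial_s\ell^{-2}\partial_s+b_1\partial_h+b_2\partial_s$ with $b_1,b_2\in C^\infty_b$. Let $2c_0=\min(1,\inf g^2,\inf\ell^{-2})$. Using \eqref{comm} and the bound $\|f\|_m\le A^{-1}\|f\|_{m\Lambda}$, we find
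\[
 \Re\langle(A^2-\Delta_k)f,f\rangle_m\,\ge\,(2c_0-C/A)\,\|f\|_{m\Lambda}^2\,.
\]
We fix $A\ge C/c_0$, which gives (b).

Applying (b) with the weight $m\Lambda$ and using Schwarz's inequality, we obtain
\[
 c_0\|f\|_{m\Lambda^2}\,\le\,\|\Delta_kf\|_m+A^2\|f\|_m\,.
\]
If $k^2\ge2A^2/c_0$, the last term can be absorbed in the left-hand side. For the finitely many other values of $k$, choose $N$ such that $H_m\subset H^{-N}$. Then, for any $\varepsilon>0$,
\[
 \|f\|_m\le\varepsilon\|f\|_{m\Lambda^2}+C_\varepsilon\|f\|_{H^{-N}}\,,\qquad\|f\|_{H^{-N}}\le C\|\Delta_kf\|_{H^{-N}}\le C\|\Delta_kf\|_m\,.
\]
In all cases $\|f\|_{m\Lambda^2}\le C\|\Delta_kf\|_m$. Since $\Delta_k$ is a bijection of $\cS$, this is (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} Y. Almog and B. Helffer, On the stability of laminar flows between plates, {\em Arch. Ration. Mech. Anal.} 241 (2021).

\bibitem{BG} G. K. Batchelor and A. E. Gill, Analysis of the stability of axisymmetric jets, {\em J. Fluid Mech.} 14 (1962).

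\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, {\em Ann. of Math.} 185 (2017).

\bibitem{BVW} J. Bedrossian, V. Vicol and F. Wang, The Sobolev stability threshold for 2D shear flows near Couette, {\em J. Nonlinear Sci.} 28 (2018).

\bibitem{BCM} E. Bru\`e, M. Coti Zelati and E. Marconi, Enhanced dissipation for two-dimensional Hamiltonian flows, arXiv:2211.14057.

\bibitem{CWZ1} Q. Chen, D. Wei and Z. Zhang, Linear stability of pipe Poiseuille flow at high Reynolds number regime, {\em Comm. Pure Appl. Math.} 76 (2023).

\bibitem{CWZ2} Q. Chen, D. Wei and Z. Zhang, Linear inviscid damping and enhanced dissipation for monotone shear flows, {\em Comm. Math. Phys.} 400 (2023).

\bibitem{CWZ3} Q. Chen, D. Wei and Z. Zhang, Transition threshold for the 3D Couette flow in a finite channel, {\em Mem. Amer. Math. Soc.} 296 (2024).

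\bibitem{CZG} M. Coti Zelati and Th. Gallay, Enhanced dissipation and Taylor dispersion in higher-dimensional parallel shear flows, {\em J. London Math. Soc.} 108 (2023).

\bibitem{De} K. Deguchi, Inviscid instability of a unidirectional flow sheared in two transverse directions, {\em J. Fluid Mech.} 874 (2019).

\bibitem{DJS} M. Dolce, C. J. P. Johansson and M. Sorella, Dissipation enhancing properties for a class of Hamiltonian flows with closed streamlines, arXiv:2407.06884.

\bibitem{DR} P. G. Drazin and W. H. Reid, {\em Hydrodynamic Stability}, Cambridge University Press, 1981.

\bibitem{DZ} S. Dyatlov and M. Zworski, Microlocal analysis of forced waves, {\em Pure Appl. Anal.} 1 (2019).

\bibitem{GZ} J. Galkowski and M. Zworski, Viscosity limits for zeroth-order pseudodifferential operators, {\em Comm. Pure Appl. Math.} 75 (2022).

\bibitem{GS} I. C. Gohberg and E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, {\em Math. USSR Sb.} 13 (1971).

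\bibitem{Ho} L. M. Hocking, Long wavelength disturbances to non-planar parallel flow, {\em J. Fluid Mech.} 31 (1968).

\bibitem{Jia} H. Jia, Uniform linear inviscid damping and enhanced dissipation near monotonic shear flows in high Reynolds number regime (I): the whole space case, {\em J. Math. Fluid Mech.} 25 (2023).

\bibitem{Le} J. L. Lewis, Capacitary functions in convex rings, {\em Arch. Rational Mech. Anal.} 66 (1977).

\bibitem{LWZ} T. Li, D. Wei and Z. Zhang, Pseudospectral bound and transition threshold for the 3D Kolmogorov flow, {\em Comm. Pure Appl. Math.} 73 (2020).

\bibitem{WZ} D. Wei and Z. Zhang, Transition threshold for the 3D Couette flow in Sobolev space, {\em Comm. Pure Appl. Math.} 74 (2021).

\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping for a class of monotone shear flow in Sobolev spaces, {\em Comm. Pure Appl. Math.} 71 (2018).

\bibitem{Zw} M. Zworski, {\em Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

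\end{thebibliography}

\end{document}
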